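\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\Ex}{\mathbb E}
\newcommand{\E}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\FZ}[1]{\mathcal F^{#1}_{\mathbb Z}}
\newcommand{\SZ}[1]{\mathcal S^{#1}_{\mathbb Z}}
\newcommand{\tn}[1]{|#1|_{\mathbb T}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\title[Singular $L^p$-bundles in every codimension]{Weak closure of singular abelian $L^p$-bundles in every dimension and codimension}
\author{Claude}
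\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $L^p$ $k$-forms on $B^n$ with integer fluxes form a weakly sequentially closed class for all $1\le k\le n-1$ and all $p\ge1$, including $p=1$. When the fluxes are tested on all cycles and $p<\infty$, this class is the closure of the forms with polyhedral singularities. It consists exactly of the forms $F$ for which $dF$ bounds an integer rectifiable current, and this current can be taken of mass at most $C\|F\|_{L^1}$. It follows that integral and real filling volumes in $\R^n$ are comparable, which answers a question of R.~Young.
\end{abstract}
\maketitle

\section{Introduction}
Fix integers $1\le k\le n-1$. We study two classes of $k$-forms $F\in L^p(B^n)$. The class $\SZ p$ is defined by the condition
$$
\int_{a+rRS^k}F\in\Z\quad\text{for a.e. }(a,r,R)\in\R^n\times\R^+\times SO(n)\text{ with }a+rRS^k\subset B^n .
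$$
The class $\FZ p\subset\SZ p$ is defined by asking, for every compactly supported integral $k$-cycle $\Gamma$, that
$$
\int_{\Gamma+a}F\in\Z\quad\text{for a.e. }a\in\R^n\text{ with }\spt\Gamma+a\subset B^n.
$$

For $n=3$, $k=2$, the class $\SZ p$ is the class of vectorfields with integer fluxes of Petrache and Rivi\`ere \cite{PR}.\footnote{They require integrality for every center $a$ and a.e.\ radius. This is equivalent, because the flux, as an $L^1$ function of the radius, depends continuously on $a$.} They proved that it is weakly sequentially closed for $1<p<3/2$, and that for $p=1$ every vector measure is a limit of its elements in the sense of measures. We remove the restrictions on $n$, $k$ and $p$, and we quantify the failure of closure for measures. For a sequence $(F_j)$ bounded in $L^1$, set
$$
\omega(F_j):=\lim_{M\to\infty}\limsup_{j\to\infty}\int_{\{|F_j|>M\}}|F_j| .
$$

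\begin{theorem}\label{closure}
Let $1\le k\le n-1$.
\begin{enumerate}
\item[(a)] For every $1\le p\le\infty$, the classes $\SZ p$ and $\FZ p$ are sequentially closed in the weak topology of $L^p$ (weak-$*$ if $p=\infty$).
\item[(b)] Let $F$ be a $k$-form on $B^n$ whose coefficients are finite measures, and let $\dist(F,\FZ1)$ be its distance to $\FZ1$ in total variation. If $F_j\in\FZ1$ is bounded in $L^1$ and converges to $F$ in the sense of measures, then
$$
\dist(F,\FZ1)\le C(n)\,\omega(F_j).
$$
Conversely, every such $F$ is the limit of such a sequence with $\omega(F_j)\le C(n)\dist(F,\FZ1)$.
\end{enumerate}
\end{theorem}

Part (a) fails for $k=0$, since integer valued functions can oscillate. The elements of $\FZ p$ are described in Theorem \ref{main} below.

\section{Motivation: abelian Yang--Mills theory in any dimension}

\subsection{Singular bundles and earlier results}
Suitably normalized, the curvature of a $U(1)$-bundle is a closed $2$-form with integer periods. To minimize $\int|F|^p$ while allowing topological singularities, one needs a weakly closed class containing the curvatures of bundles defined off a set of codimension $3$. The same question makes sense in any degree $k$, and the model singular objects are the following.

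\begin{definition}
A $k$-form $F$ belongs to $\mathcal R^\infty$ if it extends to an $L^p$ form on a ball $B_r$, $r>1$, on which $dF$ is an integer polyhedral chain of dimension $n-k-1$ and $F$ is smooth off the polyhedra of this chain.
\end{definition}

Here and below we identify an $(n-l)$-current with an $l$-form having distributional coefficients, so that $\de=\pm d$.

For $n=3$, $k=2$, the class $\SZ p$ was introduced by Kessel and Rivi\`ere \cite{KR}, who announced the strong density of $\mathcal R^\infty$ in it. Caniato \cite{C} gave a complete proof of density for the class defined by cubes instead of spheres. The closure theorem of \cite{PR} rests on a distance between slices, and its proof was simplified in \cite{P}. The strongest result we know of is due to Caniato and Gaia \cite{CG}. For $k=n-1$ they prove that $\FZ p$ is the strong closure of $\mathcal R^\infty$, that its elements admit connections, and that it is weakly sequentially closed for $1<p<\infty$. The case $k=1$ belongs to the theory of Sobolev maps into the circle \cite{BM}. We know of no earlier result for $2\le k\le n-2$, the range which contains curvatures in dimension $n\ge4$.

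\subsection{The basic difficulty: connections in higher codimension}
A \emph{connection} for $F$ is an integer rectifiable $(n-k)$-current $I$ of finite mass with $dI=dF$. The form $F$ is itself a real filling of $dF$. When $k=1$ or $k=n-1$, integer fillings cost no more than real ones, and this produces $I$. In the other degrees they can cost more, as L.~C.~Young discovered \cite{LY}. R.~Young \cite{Y} proved that filling a cycle $T$ costs at most a constant $c(\nu)$ times as much as filling $\nu T$. He asked whether the ratio between the integral and the real filling volume is bounded. To construct connections for $p=1$ we have to answer this question.

\subsection{Main result}
\begin{theorem}[Main Theorem]\label{main}
Let $1\le k\le n-1$ and $1\le p<\infty$. For a $k$-form $F\in L^p(B^n)$ the following are equivalent:
\begin{enumerate}
\item[(i)] $F\in\FZ p$;
\item[(ii)] $\int_{\de\tau}F\in\Z$ for a.e.\ axis-parallel $(k+1)$-cube $\tau\subset B^n$;
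\item[(iii)] $F$ is the strong $L^p$-limit of a sequence in $\mathcal R^\infty$;
\item[(iv)] $F$ is the weak $L^p$-limit of a sequence in $\mathcal R^\infty$;
\item[(v)] $dF=dI$ in $B^n$ for an integer rectifiable $(n-k)$-current $I$ of finite mass.
\end{enumerate}
In \emph{(v)} one can take $\M(I)\le C(n)\|F\|_{L^1}$. If $p\ge1+1/k$, these conditions are equivalent to $dF=0$.
\end{theorem}

\begin{corollary}[Integral and real filling volumes]\label{filling}
Let $U$ be a compactly supported real normal current in $\R^n$, of dimension between $1$ and $n-1$, whose boundary is an integral current. Then there is an integral current $J$ with $\de J=\de U$ and $\M(J)\le C(n)\M(U)$.
\end{corollary}

Theorem \ref{closure} also makes the direct method available. For $1<p<\infty$, $F_0\in\FZ p$ and $\Omega\subset B^n$ open, $\int|F|^p$ attains its minimum among the $F\in\FZ p$ equal to $F_0$ outside $\Omega$.

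\begin{rmk}
We do not prove that $\SZ p=\FZ p$, and we do not use it. Theorem \ref{closure}(a) is proved directly for each of the two classes.
\end{rmk}

\subsection{Main points of the proof and outline of the paper}
In \emph{Section \ref{sec:flux}} we show that weak convergence of forms implies strong convergence of their fluxes, once we average over rotations. The mechanism is that of velocity averaging lemmas \cite{GLPS}, and it gives Theorem \ref{closure}(a) without any slice distance.

In \emph{Sections \ref{sec:operator} and \ref{sec:density}} we prove strong density using a linear operator, a singular variant of Whitney's forms \cite{Wh} on a randomly translated grid as in \cite{W}.

To build a connection we compare the approximations on all dyadic grids. Estimating each scale separately loses a logarithm, as in the $V\log V$ bound of \cite{Y}. We avoid this loss by lifting the fluxes of $2F$ from $\R/\Z$ to $\R$ with a random threshold, a device used for $BV$ maps in \cite{DI}. In \emph{Section \ref{sec:lemmas}} we show that the lift can only be inconsistent where some $k$-plane carries flux in two different places, and that this event is summable over all scales. \emph{Section \ref{sec:proof}} deduces a connection for $2F$ and removes the factor $2$ by the theorem of \cite{Y}. \emph{Section \ref{sec:p1}} proves Theorem \ref{closure}(b).

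Forms on $B^n$ are extended by zero. The letter $C$ denotes constants which depend only on $n$ and $p$ unless otherwise stated, and $\Ex$ denotes expectation.

\section{The strong convergence theorem for fluxes}\label{sec:flux}
Let $\Gamma$ be a compactly supported integer rectifiable $k$-current. For $F\in L^1(\R^n)$, $R\in SO(n)$ and $a\in\R^n$, put
$$
\Phi F(R,a):=\int_{R\Gamma+a}F=\int\langle F(a+Rx),R\vec\Gamma(x)\rangle\,d\|\Gamma\|(x).
$$
By Fubini's theorem, for every $R$ this is defined for a.e.\ $a$, and
\begin{equation}\label{fubini}
\|\Phi F(R,\cdot)\|_{L^1(\R^n)}\le\M(\Gamma)\|F\|_{L^1}.
\end{equation}
Approximating $F$ by continuous forms shows that $R\mapsto\Phi F(R,\cdot)\in L^1$ is continuous.

\begin{theorem}\label{flux}
If $F_j\rightharpoonup F$ weakly in $L^1(\R^n)$, with supports in a fixed ball, then $\Phi F_j\to\Phi F$ strongly in $L^1(SO(n)\times\R^n)$.
\end{theorem}
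\begin{proof}
We may assume $F=0$. Let $\gamma(\xi)=\int e^{i\xi\cdot x}\vec\Gamma(x)\,d\|\Gamma\|(x)$, and let $\phi(t)$ be the mean of $e^{it\theta_1}$ over $\theta\in S^{n-1}$. Then
$$
m(\xi):=\int_{SO(n)}|\gamma(R^{-1}\xi)|^2dR=\iint\phi(|\xi||x-y|)\,\vec\Gamma(x)\cdot\vec\Gamma(y)\,d\|\Gamma\|(x)\,d\|\Gamma\|(y).
$$
Since $n\ge2$, we have $\phi(t)\to0$ as $t\to\infty$. Since $k\ge1$, the measure $\|\Gamma\|$ has no atoms. By dominated convergence, the bounded function $m$ tends to $0$ at infinity.

Let $\eta_\delta$ be a standard mollifier. Plancherel's theorem in the variable $a$ gives, for $G\in L^1\cap L^2$,
$$
\|\Phi(G-\eta_\delta*G)\|_{L^2}^2\le q(\delta)\|G\|_{L^2}^2,\qquad q(\delta):=\sup_\xi m(\xi)|1-\hat\eta(\delta\xi)|^2,
$$
and $q(\delta)\to0$ as $\delta\to0$. Apply this to $G=F_j1_{\{|F_j|\le M\}}$, and apply \eqref{fubini} to the rest of $F_j$. All supports lie in a fixed compact set, so for $\delta\le 1$
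$$
\|\Phi F_j\|_{L^1}\le\M(\Gamma)\|\eta_\delta*F_j\|_{L^1}+C'M\sqrt{q(\delta)}+2\M(\Gamma)\int_{\{|F_j|>M\}}|F_j|,
$$
with $C'$ independent of $j,\delta,M$. For fixed $\delta$, the forms $\eta_\delta*F_j$ tend to $0$ pointwise and boundedly, hence in $L^1$. The $F_j$ are uniformly integrable by the Dunford--Pettis theorem. Now let $j\to\infty$, then $\delta\to0$, then $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closure}(a)]
In all cases $F_j\rightharpoonup F$ weakly in $L^1$. Suppose $F_j\in\SZ p$. For a.e.\ $r$, with $\Gamma=rS^k$, each $\Phi F_j$ is an integer at a.e.\ $(R,a)$ such that $R\spt\Gamma+a\subset B^n$. By Theorem \ref{flux} the same holds for $\Phi F$, so $F\in\SZ p$.

If $F_j\in\FZ p$, the same argument applies to every integral cycle $\Gamma$. Continuity in $R$ then lets us pass from a.e.\ rotation to $R=\mathrm{Id}$.
\end{proof}

\section{Definition of the approximation operator}\label{sec:operator}
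Consider the cubical grid with vertices $a+\e\Z^n$. Its $l$-cells are $\sigma=z+\e[0,1]^J$, where $z$ is a vertex and $|J|=l$; we orient them by $dx_J$. Let $m_{z,J}$ be the measure $\mathcal H^{n-l}$ restricted to the dual cube
$$
\{x:\ x_i=z_i+\e/2\text{ for }i\in J,\quad|x_i-z_i|\le\e/2\text{ for }i\notin J\},
$$
and put $\sigma^*=m_{z,J}\,dx_J$. For a real $l$-cochain $c$ define
$$
\Pi c=\sum_\sigma c(\sigma)\sigma^*,\qquad \delta c(\tau)=c(\de\tau),\qquad \|c\|_1=\sum_\sigma|c(\sigma)|.
$$
For $i\notin J$ we have $\de_im_{z,J}=m_{z-\e e_i,J\cup\{i\}}-m_{z,J\cup\{i\}}$. Hence
\begin{equation}\label{chainmap}
d\Pi c=\Pi\delta c,\qquad\M(\Pi c)=\e^{n-l}\|c\|_1 .
\end{equation}

Let $\rho=\eta*1_{[-1/2,1/2]^n}$, with $\eta$ a standard mollifier, and let
$$
Y(x)=x\int_1^\infty\rho(tx)t^{n-1}dt .
$$
The field $Y$ has compact support, is smooth off $0$, and satisfies $|Y|\le C|x|^{1-n}$. A change of variables gives $\int Y\cdot\nabla\varphi=\int\rho\varphi-\varphi(0)$, that is, $\operatorname{div}Y=\delta_0-\rho$. Put $\rho_\e=\e^{-n}\rho(\cdot/\e)$, $Y_\e=\e^{1-n}Y(\cdot/\e)$ and $K_\e U=\sum_iY_{\e,i}*\iota_{e_i}U$. Cartan's formula $d\iota_{e_i}+\iota_{e_i}d=\de_i$ yields $dK_\e U+K_\e dU=U-\rho_\e*U$. Therefore
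\begin{equation}\label{homotopy}
P_\e U:=\rho_\e*U+K_\e dU=U-dK_\e U\quad\text{satisfies}\quad dP_\e U=dU.
\end{equation}
For a $k$-cochain $c$ we define
$$
\E c:=P_\e\Pi c=\sum_\sigma c(\sigma)w_\sigma,\qquad w_\sigma:=P_\e\sigma^* .
$$
Then $d\E c=\Pi\delta c$, and $\E c$ is smooth off $\spt\Pi\delta c$. For a $k$-form $F$ we write $c_F(\sigma)=\int_\sigma F$.

\begin{proposition}\label{approx}
Let $1\le p<1+1/k$. Then
\begin{equation}\label{bound}
\|\E c\|_{L^p}^p\le C\e^{n-kp}\sum_\sigma|c(\sigma)|^p .
\end{equation}
If $F\in L^p(\R^n)$ and $a$ is uniformly distributed in $[0,\e]^n$, then $\Ex\|\E c_F-F\|_{L^p}^p\to0$ as $\e\to0$.
\end{proposition}
\begin{proof}
Take $\e=1$ first. The current $d\sigma^*$ is a signed sum of cubes of dimension $n-k-1$. If $Q$ is one of them and $L$ is its affine span, then
$$
\int_Q|x-y|^{1-n}d\mathcal H^{n-k-1}(y)\le C\dist(x,L)^{-k}.
$$
This is locally in $L^p$, because $L$ has codimension $k+1>kp$. So $w_\sigma\in L^p$. By scaling, for general $\e$ we have $\|w_\sigma\|^p_{L^p}\le C\e^{n-kp}$, and $w_\sigma$ is supported within distance $C\e$ of $\sigma$. Bounded overlap gives \eqref{bound}.

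For $f\geq0$, Fubini's theorem gives
\begin{equation}\label{average}
\Ex\sum_{\sigma}\int_\sigma f\,d\mathcal H^k=\binom nk\e^{k-n}\int_{\R^n}f .
\end{equation}
Combining this with \eqref{bound} and H\"older's inequality on each cell, we get $\Ex\|\E c_F\|_{L^p}^p\le C\|F\|_{L^p}^p$. So it suffices to prove convergence for $F\in C_c^\infty$.

If $F$ is constant, then $\delta c_F=0$, and the convolution of $\Pi c_F$ with $\e^{-n}1_{[-\e/2,\e/2]^n}$ equals $F$. Hence $\E c_F=F$. If $F\in C_c^\infty$, then near each $n$-cell $F$ differs from a constant by $O(\e)$. By locality and \eqref{bound}, $\|\E c_F-F\|_{L^p}=O(\e)$ uniformly in $a$.
\end{proof}

\section{Application of the operator: strong density}\label{sec:density}
\begin{lemma}\label{intersection}
Let $\Omega$ be a ball or $\R^n$, and let $F\in L^1(\Omega)$ be a $k$-form. Suppose that in $\Omega$ either $dF=S$ or $dF=dS$, where $S$ is an integer rectifiable current of finite mass. Then $\int_{\Gamma+a}F\in\Z$ for every compactly supported integral $k$-cycle $\Gamma$ and a.e.\ $a$ with $\spt\Gamma+a\subset\Omega$.
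\end{lemma}
\begin{proof}
Let $\varphi$ be a test function supported in the set of these $a$, and write $U_\varphi(x)=\int\varphi(a)U(x+a)\,da$. Let $\Gamma=\de T_0$, where $T_0$ is a cone in the convex hull of $\spt\Gamma$. Then
$$
\int\varphi(a)\Big(\int_{\Gamma+a}F\Big)da=\Gamma(F_\varphi)=T_0((dF)_\varphi)=T(S_\varphi),
$$
with $T=T_0$ in the first case and $T=\Gamma$ in the second. The dimensions of $T$ and $S$ add up to $n$. Let $\Sigma,\Sigma'$ be their carriers and $\theta,\theta'$ their multiplicities, and let $\xi$ be the unit simple covector orienting the normal space of $S$. Then
$$
T(S_\varphi)=\int_\Sigma\int_{\Sigma'}\varphi(y-x)\,\theta(x)\theta'(y)\,\langle\xi(y),\vec T(x)\rangle .
$$
The Jacobian of $(x,y)\mapsto y-x$ on $\Sigma\times\Sigma'$ is $|\langle\xi,\vec T\rangle|$. By the area formula the last integral equals $\int\varphi N$, where $N(a)=\sum_{y-x=a}\pm\theta(x)\theta'(y)$ is integrable and integer valued.
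\end{proof}

\begin{proposition}\label{density}
In Theorem \ref{main}, condition \emph{(ii)} implies \emph{(iii)}. If $p\ge1+1/k$, it also implies $dF=0$.
\end{proposition}
\begin{proof}
For a.e.\ $\e$ and a.e.\ $a$, we have $\delta c_F(\tau)\in\Z$ for all cells $\tau\subset B^n$. We use only such $\e$ and $a$. Then $d\E c_F$ is an integer polyhedral chain in $B_{1-C\e}$.

Let $p<1+1/k$. By Proposition \ref{approx} there are grids with $\e\to0$ and $\E c_F\to F$ in $L^p$. With $r=1-2C\e$, the forms $r^k(\E c_F)(r\,\cdot)$ belong to $\mathcal R^\infty$ and converge to $F$ in $L^p(B^n)$.

Let $p\ge1+1/k$, and put $E_\e=\{|F|>\e^{-k}/(4k+4)\}$. The part of $\de\tau$ outside $E_\e$ contributes at most $1/2$ to the integer $\delta c_F(\tau)$. So $|\delta c_F(\tau)|\le2\int_{\de\tau\cap E_\e}|F|$, and by \eqref{average}
$$
\Ex\,\e^{n-k-1}\sum_{\tau\subset B^n}|\delta c_F(\tau)|\le\frac C\e\int_{E_\e}|F|\le C\int_{E_\e}|F|^{1+1/k}\to0 .
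$$
By \eqref{chainmap} and Proposition \ref{approx} with exponent $1$, it follows that $dF=0$ in $B^n$. Dilating and mollifying $F$ then gives (iii).
\end{proof}

\section{Three lemmas needed for the connection}\label{sec:lemmas}
Write $\tn x=\dist(x,\Z)$. When $\tn x<1/2$, let $\langle x\rangle$ be $x$ minus the nearest integer. For $t\in[1/8,3/8]$ define
$$
g_t(x)=\begin{cases}2\langle x\rangle&\text{if }\tn x\le t,\\ 2\langle x-\frac12\rangle&\text{if }\tn x>t.\end{cases}
$$
The function $g_t$ is odd, $|g_t|<1$, and $g_t(x)-2x\in\Z$. Let $\Ex_t$ denote the average over $t\in[1/8,3/8]$, and put $\kappa=2^{-k-5}$.

\begin{lemma}\label{rounding}
Let $x_1,\dots,x_m$, with $2\le m\le2^{k+1}$, be real numbers with integer sum, and suppose $\tn{x_i}<\kappa$ for $i\ge3$. Then
$$
\Ex_t\Big|\sum_ig_t(x_i)\Big|\le C\tn{x_1+x_2}.
$$
If also $\tn{x_2}<\kappa$, then $\sum_ig_t(x_i)=0$ for all $t$.
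\end{lemma}
\begin{proof}
The sum $\sum g_t(x_i)$ is an integer of size at most $m$, and $\beta:=\tn{x_1+x_2}<1/16$. Suppose that $\tn{x_1}$ and $\tn{x_2}$ are both $\le t$ or both $>t$. Then $\frac12(g_t(x_1)+g_t(x_2))$ has size at most $3/4$ and is congruent to $x_1+x_2$ modulo $1$, so its size is $\beta$. Hence $|\sum g_t(x_i)|\le2\beta+2m\kappa<1$, and the sum vanishes.

The remaining values of $t$ lie between $\tn{x_1}$ and $\tn{x_2}$, an interval of length at most $\beta$. If $\tn{x_2}<\kappa$, this interval lies below $1/8$.
\end{proof}

We now fix an arrangement of hyperplanes in $\R^{k+1}$. It consists of the hyperplanes of the faces of $\tau_0=[0,1]^{k+1}$, together with $6k+2$ \emph{far} hyperplanes
$$
\{x\cdot\nu_i=\pm(k+2)\},\qquad i=1,\dots,3k+1,
$$
where the $\nu_i$ are unit vectors, any $k+1$ of which are linearly independent. The far hyperplanes miss $\tau_0$, so $\tau_0$ is the closure of a chamber. An unbounded chamber contains a ray, and the direction of this ray is orthogonal to at most $k$ of the $\nu_i$. Therefore
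\begin{equation}\label{far}
\begin{gathered}\text{at least $2k+1$ far hyperplanes separate $\tau_0$}\\ \text{from any given unbounded chamber.}\end{gathered}
\end{equation}
We call \emph{walls} the facets of the bounded chambers. Let $N$ be their number and $\lambda=\kappa/N$. A \emph{path} is a sequence of chambers in which consecutive ones share a wall, and $H(w)$ is the hyperplane containing the wall $w$.

\begin{lemma}\label{arrangement}
Let $A$ be a real function on oriented walls, odd under change of orientation, whose sum over the boundary of each bounded chamber is an integer. Put
$$
D=\max\{\tn{A(w)}\tn{A(w')}:\ w\ne w',\ H(w)=H(w')\}.
$$
Then $\Ex_t\big|\sum_{w\subset\de\tau_0}g_t(A(w))\big|\le CD$, the faces being oriented outwards.
\end{lemma}
\begin{proof}
The bound is trivial if $D\ge\lambda^2$. It follows from Lemma \ref{rounding} if all faces of $\tau_0$ have $\tn A<\kappa$. So assume that $D<\lambda^2$ and that a face $w_1$ has $\tn{A(w_1)}\ge\kappa$. Call a wall \emph{heavy} if $\tn A\ge\lambda$. By the definition of $D$,
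\begin{equation}\label{heavy}
\text{if $w$ is heavy, every other wall in $H(w)$ has }\tn A\le D/\lambda<\lambda.
\end{equation}

\textbf{Step 1.} \emph{If $\tn{A(w)}\ge\kappa$, each of the two chambers adjacent to $w$ is joined to an unbounded chamber by a (possibly trivial) path of heavy walls which does not cross $H(w)$.}

Consider the chambers that can be reached from the given one through heavy walls other than $w$. By \eqref{heavy} they all lie on one side of $H(w)$. Suppose they are all bounded. The boundary of their union consists of $w$ and of walls that are not heavy, and the sum of $A$ over it is an integer. This gives $\tn{A(w)}<N\lambda=\kappa$, a contradiction.

\textbf{Step 2.} Apply Step 1 on both sides of $w_1$. We obtain two simple paths $\gamma_1,\gamma_2$ of heavy walls from $\tau_0$ to unbounded chambers. The path $\gamma_1$ starts with $w_1$ and then stays beyond $H(w_1)$, while $\gamma_2$ does not cross $H(w_1)$. So they have no wall in common, and by \eqref{heavy} they cross disjoint sets of hyperplanes. Let $w_2$ be the first wall of $\gamma_2$; it is a face of $\tau_0$. By \eqref{heavy}, after its first step $\gamma_2$ stays beyond $H(w_2)$.

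\textbf{Step 3.} Let $W$ be the set of chambers that can be reached from $\tau_0$ through walls other than $w_1,w_2$ having $\tn A>D/\lambda$. By \eqref{heavy}, such paths cross neither $H(w_1)$ nor $H(w_2)$. So they meet $\gamma_1$ and $\gamma_2$ only at $\tau_0$, and use none of their walls. By \eqref{heavy} again, they cross no hyperplane crossed by $\gamma_1$ or $\gamma_2$.

If $W$ contained an unbounded chamber, \eqref{far} would give three disjoint sets of $2k+1$ far hyperplanes. There are only $6k+2$, so all chambers in $W$ are bounded. Summing $A$ over the boundary of their union gives
$$
\tn{A(w_1)+A(w_2)}\le ND/\lambda .
$$
Every other face $w_3$ of $\tau_0$ has $\tn{A(w_3)}<\kappa$. Otherwise Step 1, applied on the outer side of $w_3$, would put an unbounded chamber in $W$. Now Lemma \ref{rounding} concludes the proof.
\end{proof}

\begin{lemma}\label{packing}
Let $w,w'\subset\R^n$ be convex $k$-dimensional polytopes in a common $k$-plane, with disjoint relative interiors. Let $h(s)=1-e^{-s}$, $\e_0>0$ and $\e_j=2^{-j}\e_0$. Then, for $0\le f\in L^1(\R^n)$,
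$$
\sum_{j\ge0}\e_j^{-k}\int_{\R^n}h\Big(\int_{z+\e_jw}f\Big)\,h\Big(\int_{z+\e_jw'}f\Big)\,dz\le C(w,w')\|f\|_{L^1}.
$$
\end{lemma}
\begin{proof}
By Fubini's theorem over the parallel $k$-planes, we may replace $\R^n$ by $\R^k$. Let $Z$ be a Poisson point process with intensity $f\,dx$. The integrand is the probability that $Z$ meets the interiors of both $z+\e_jw$ and $z+\e_jw'$, and $\Ex\,\#Z=\|f\|_{L^1}$. So it suffices to show, for a finite set $Z$, that
$$
\sum_j\e_j^{-k}|E_j|\le C\,\#Z,
$$
where $E_j$ is the set of $z$ for which both interiors meet $Z$. Here $C$ may depend on $w,w'$.

Enumerate $Z$ so that each $z_i$ is a point farthest from $\{z_1,\dots,z_{i-1}\}$, and call this distance $r_i$, with $r_1=\infty$. The sequence $r_i$ is nonincreasing.

Let $z\in E_j$, take $y,y'\in Z$ in the two interiors, and put $r=|y-y'|\le C\e_j$. The points $z_i$ with $r_i\ge r/4$ form an initial segment, and every point of $Z$ is at distance less than $r/4$ from this segment. Choose points of the segment that are this close to $y$ and to $y'$. They are distinct and less than $3r/2$ apart, so the later one, $z_i$, satisfies $r/4\le r_i\le3r/2$. The line segment $[y,y']$ meets $\de(z+\e_jw)$. Hence
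$$
r_i\le C\e_j,\qquad\dist\big(z_i,\de(z+\e_jw)\big)\le 5r/4\le 5r_i .
$$
For given $i$ and $j$, the set of such $z$ has measure at most $Cr_i\e_j^{k-1}$. Therefore
$$
\sum_j\e_j^{-k}|E_j|\le C\sum_{i\ge2}\ \sum_{j:\,C\e_j\ge r_i}\frac{r_i}{\e_j}\le C\,\#Z.\qedhere
$$
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}
Let $\mathcal G$ be the group of compactly supported $k$-forms in $L^1(\R^n)$ which have integer flux through a.e.\ translate of every integer polyhedral $k$-cycle.

\begin{proposition}\label{double}
For $F\in\mathcal G$ there is a compactly supported integer rectifiable $(n-k)$-current $I$ with $dI=2\,dF$ and $\M(I)\le C\|F\|_{L^1}$.
\end{proposition}
\begin{proof}
Consider the nested grids with vertices $a+\e_j\Z^n$, where $\e_j=2^{-j}\e_0$. Choose $a\in[0,\e_0]^n$ and $t\in[1/8,3/8]$ uniformly and independently. Take $\e_0$ so large that the $k$-skeleton of the coarsest grid misses $\spt F$ with probability at least $1/2$.

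Let $c_j$ and $\Pi_j$ be $c_F$ and $\Pi$ on the $j$-th grid. For a cochain $u$ on grid $j+1$, define the cochain $\pi u$ on grid $j$ by summing $u$ over the cells that subdivide a given cell. Then $\pi\delta=\delta\pi$ and $\pi c_{j+1}=c_j$. Put
$$
u_j=g_t\circ c_j,\qquad m_j=2c_j-u_j,\qquad b_j=\delta u_j,\qquad e_j=u_j-\pi u_{j+1}.
$$
Almost surely $m_j$, $b_j$ and $e_j$ are integer valued.

\textbf{Step 1.} We claim that
\begin{equation}\label{carleson}
\Ex\sum_{j\ge0}\e_j^{n-k}\big(\|b_j\|_1+\|e_j\|_1\big)\le C\|F\|_{L^1}.
\end{equation}
For a cell $\tau=z+\e_j[0,1]^J$ with $|J|=k+1$, place the arrangement of Section \ref{sec:lemmas} in $\R^J$ and set $A(w)=\int_{z+\e_jw}F$. For a.e.\ $z$, Lemma \ref{arrangement} applies and gives $\Ex_t|b_j(\tau)|\le CD$.

For a $k$-cell $\sigma$, apply Lemma \ref{rounding} to $x_1=-c_j(\sigma)$ and to the values $x_2,x_3,\dots$ of $c_{j+1}$ on the $2^k$ subcells, ordered so that $\tn{x_2}$ is the largest among the subcells. Let $D'$ be the largest product $\tn{x_i}\tn{x_l}$ over distinct subcells. There are three cases.
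\begin{itemize}
\item If $\tn{x_2}<\kappa$, then $e_j(\sigma)=0$.
\item If $D'\ge\kappa^2$, then trivially $|e_j(\sigma)|\le CD'$.
\item Otherwise $\tn{x_i}\le D'/\kappa<\kappa$ for $i\ge3$, and $\tn{x_1+x_2}\le2^kD'/\kappa$.
\end{itemize}
In all cases $\Ex_t|e_j(\sigma)|\le CD'$.

Now $\tn{\int_wF}\le2h(\int_w|F|)$ for every $k$-polytope $w$. So $D$ and $D'$ are bounded by sums of the integrands of Lemma \ref{packing}, with $f=|F|$, over a finite family of pairs $(w,w')$ that depends only on $n$ and $k$. Averaging over $a$ turns the sum over the vertices $z$ into $\e_j^{-n}\int dz$. Lemma \ref{packing} then gives \eqref{carleson}.

\textbf{Step 2.} If $|c_j(\sigma)|\le1/8$, then $m_j(\sigma)=0$. Otherwise
$$
|m_j(\sigma)|\le10|c_j(\sigma)|\le20\int_{\sigma\cap\{|F|>\e_j^{-k}/16\}}|F| .
$$
By \eqref{average}, $\Ex\,\M(\Pi_jm_j)\to0$. By Proposition \ref{approx}, $\Ex\|\E c_j-F\|_{L^1}\to0$. So, along a subsequence and almost surely,
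\begin{equation}\label{limit}
\Pi_jb_j=2\,d\E c_j-d\Pi_jm_j\to2\,dF\quad\text{in }\mathcal D'.
\end{equation}
By Markov's inequality we can fix $(a,t)$ such that \eqref{limit} holds, the sum in \eqref{carleson} is at most $C\|F\|_{L^1}$, and $c_0=0$. In particular $b_0=0$.

\textbf{Step 3.} Fix $j$, put $\e=\e_{j+1}$, and take $a$ as the origin. Let $\theta:\R\to\R$ be the continuous map which, for each $l\in\Z$, equals $(2l+1)\e$ on $[(2l+\frac12)\e,(2l+\frac32)\e]$ and is affine between these intervals. The map $\Theta(x)=(\theta(x_1),\dots,\theta(x_n))$ is $2$-Lipschitz and moves points by at most $C\e$.

If a cell $\tau'$ of grid $j+1$ lies in a cell $\tau$ of grid $j$ of the same dimension, then $\Theta_\#\tau'^*=\tau^*$. Otherwise $\Theta$ collapses a side of the dual cube, and $\Theta_\#\tau'^*=0$. So $\Theta$ maps the integer cycle $\Pi_{j+1}b_{j+1}$ to $\Pi_j\pi b_{j+1}$. The homotopy formula \cite[4.1.9]{Fe} gives an integral current $H_j$ with
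$$
dH_j=\Pi_{j+1}b_{j+1}-\Pi_j\pi b_{j+1},\qquad\M(H_j)\le C\e_{j+1}^{n-k}\|b_{j+1}\|_1 .
$$
Since $b_j=\pi b_{j+1}+\delta e_j$, we obtain
$$
\Pi_{j+1}b_{j+1}-\Pi_jb_j=d(H_j-\Pi_je_j).
$$
The series $I=\sum_{j\ge0}(H_j-\Pi_je_j)$ converges in mass, and $\M(I)\le C\|F\|_{L^1}$. Its terms are integer rectifiable and supported in a fixed ball. By \eqref{limit} and $b_0=0$, we have $dI=2\,dF$.
\end{proof}

\begin{theorem}[R.~Young \cite{Y}]\label{young}
Let $I$ and $S$ be compactly supported integral currents in $\R^n$ with $\de I=2S$. Then there is a compactly supported integral current $J$ with $\de J=S$ and $\M(J)\le C\,\M(I)$.
\end{theorem}

This is the version for currents of \cite[Corollary 1.3]{Y}. It follows from \cite[Theorem 1.1]{Y}, by which an integral current modulo $2$ with zero boundary is congruent to an integral cycle $R$ of at most $C$ times its mass. Apply this to $I$. Then $I-R$ has even multiplicities \cite[4.2.26]{Fe}, and we take for $J$ the nearest point projection of $(I-R)/2$ onto a ball containing $\spt I$.

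\begin{proof}[Proof of Corollary \ref{filling}]
Let $U\neq0$ have dimension $n-k$, and let $F=P_\e U$ as in \eqref{homotopy}. Then $dF=dU$, and
$$
\|F\|_{L^1}\le C\big(\M(U)+\e\,\M(\de U)\big)\le C\,\M(U)
$$
for small $\e$. By Lemma \ref{intersection}, $F\in\mathcal G$. Now apply Proposition \ref{double} and Theorem \ref{young}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implications (i)$\Rightarrow$(ii) and (iii)$\Rightarrow$(iv) are clear. Proposition \ref{density} gives (ii)$\Rightarrow$(iii). Lemma \ref{intersection} gives (v)$\Rightarrow$(i) and $\mathcal R^\infty\subset\FZ p$. Together with Theorem \ref{closure}(a), the latter gives (iv)$\Rightarrow$(i). The assertion for $p\ge1+1/k$ follows from Proposition \ref{density}. It remains to deduce (v), with the mass bound, from (iii) with $p=1$.

\textbf{Step 1: forms in $\mathcal G$.} Let $F\in\mathcal G$. By Proposition \ref{approx} we can write $F=\sum G_j$ with $\sum\|G_j\|_{L^1}\le2\|F\|_{L^1}$, where each $G_j$ has compact support and each $dG_j$ is an integer polyhedral cycle. By Lemma \ref{intersection}, $G_j\in\mathcal G$. Proposition \ref{double} and Theorem \ref{young} give integral currents $J_j$ with $dJ_j=dG_j$ and $\M(J_j)\le C\|G_j\|_{L^1}$. Then $I=\sum J_j$ is a connection for $F$ of mass at most $C\|F\|_{L^1}$.

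\textbf{Step 2: extension from the ball.} Let $G\in\mathcal R^\infty$, with singular polyhedra $\Sigma$. By Lemma \ref{intersection} and continuity under small translations, $G$ has integer flux through every Lipschitz cycle in $\overline{B^n}\setminus\Sigma$.

For $|y|\le1/2$ and $y\notin\Sigma$, define a Lipschitz map $\Psi:\R^n\to\overline{B^n}$ as the identity on $B^n$, the constant $y$ outside $B_2$, and
$$
\Psi(r\theta)=y+(2-r)(\theta-y)\qquad\text{for }1\le r\le2,\ \theta\in S^{n-1}.
$$
It maps the open annulus diffeomorphically onto $B^n\setminus\{y\}$, with Jacobian at least $|\Psi-y|^{n-1}/C$. Hence
$$
\|\Psi^*G\|_{L^1(\R^n)}\le C\int_{B^n}|G(x)|\,|x-y|^{1-n}dx .
$$
By averaging, we can choose $y$ so that this is at most $C\|G\|_{L^1(B^n)}$.

The set $\Psi^{-1}(\Sigma)$ is a finite union of Lipschitz images of subsets of $\R^{n-k-1}$. So a.e.\ translate $\Gamma+a$ of a polyhedral $k$-cycle misses it, and then $\int_{\Gamma+a}\Psi^*G=\int_{\Psi_\#(\Gamma+a)}G\in\Z$. Thus $\Psi^*G\in\mathcal G$, and it is supported in $\overline{B_2}$.

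If $F$ satisfies (iii), write $F=\sum G_j$ with $G_j\in\mathcal R^\infty$ and $\sum\|G_j\|_{L^1}\le2\|F\|_{L^1}$. Summing the extensions of the $G_j$, we extend $F$ to an element of $\mathcal G$ of norm at most $C\|F\|_{L^1(B^n)}$. Apply Step 1 and restrict the connection to $B^n$.
\end{proof}

\section{The case $p=1$: convergence in the sense of measures}\label{sec:p1}
\begin{proof}[Proof of Theorem \ref{closure}(b)]
\textbf{The upper bound for the distance.} Fix $\beta>\omega(F_j)$, and choose $M$ such that $H_j:=F_j1_{\{|F_j|>M\}}$ satisfies $\limsup\|H_j\|_{L^1}<\beta$. Along a subsequence, $G_j:=F_j-H_j$ converges weakly in $L^1$ to a bounded form $G$, and $F-G$ has total variation at most $\beta$. It suffices to show that $\dist(G,\FZ1)\le C\beta$.

Use a grid of mesh $\e$ that is randomly rotated as well as translated. By Proposition \ref{approx} and dominated convergence over the rotations, $\Ex\|\E c_G-G\|_{L^1}\le\beta$ for small $\e$. Fix such an $\e$. Theorem \ref{flux}, applied to $k$-cubes, gives $c_{G_j}\to c_G$ almost surely along a subsequence. By \eqref{average} and Fatou's lemma, there is a grid for which this convergence holds, every $\delta c_{F_j}$ is an integer on the cells contained in $B^n$, and
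$$
\|\E c_G-G\|_{L^1}+\liminf_j\e^{n-k}\|c_{H_j}\|_1\le C\beta .
$$
Only finitely many cells are involved. So a subsequence of $c_{H_j}$ converges to a cochain $c'$ with $\e^{n-k}\|c'\|_1\le C\beta$, and $\delta(c_G+c')$ is an integer on the cells contained in $B^n$. By \eqref{bound}, $\|\E(c_G+c')-G\|_{L^1}\le C\beta$. Dilating as in Proposition \ref{density}, we obtain an element of $\mathcal R^\infty$ within $C\beta$ of $G$, provided $\e$ was taken small enough.

\textbf{The converse.} If $F\in\FZ1$, take a constant sequence. Otherwise write $F=G+V$, with $G\in\FZ1$ and with $V$ of total variation $\|V\|\le2\dist(F,\FZ1)$. The measure $V$ is a weak limit of finite sums $\sum\alpha_i\delta_{x_i}dx_{J_i}$ with $\sum|\alpha_i|\le C\|V\|$.

Consider one term $\alpha\delta_xdx_J$. Let $\sigma=x+\e[0,1]^J$, and choose integers $N_\e$ with $N_\e\e^{n-k}\to\alpha$. The form $N_\e w_\sigma$ belongs to $\mathcal R^\infty$, is supported in $B_{C\e}(x)$, and has $L^1$-norm at most $C|N_\e|\e^{n-k}$. By \eqref{homotopy}, its integral is $N_\e\e^{n-k}dx_J$. So it converges to $\alpha\delta_xdx_J$ as $\e\to0$.

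A diagonal argument gives $V_j\in\mathcal R^\infty$ converging to $V$ in the sense of measures, with $\|V_j\|_{L^1}\le C\|V\|$. Put $F_j=G+V_j\in\FZ1$. The sets $\{|F_j|>M\}$ have measure $O(1/M)$ uniformly in $j$, so the fixed form $G$ does not contribute to $\omega(F_j)$. Hence $\omega(F_j)\le C\|V\|$.
\end{proof}

\end{document}
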